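\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{que}[theorem]{Question}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\LL{\mathbb L}
\newcommand\OO{\mathcal O}
\newcommand\K{\operatorname{K}_0(\operatorname{Var}_{\C})}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\hyp{hyp}

\begin{document}

\title{On L-equivalence and the intersection form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two complex varieties are L-equivalent if their classes in the Grothendieck ring $\K$ agree once the class of the affine line is inverted. Meinsma conjectured that L-equivalent hyperk\"ahler manifolds are derived equivalent, and proved this for very general K3 surfaces. We show that the middle rational cohomology groups of L-equivalent smooth projective varieties are Hodge isometric. Hence any two L-equivalent K3 surfaces are joined by a chain of twisted derived equivalences and have isomorphic rational Chow motives. We also prove the conjecture itself for every K3 surface whose transcendental lattice has an integrally closed ring of Hodge endomorphisms. For the other K3 surfaces we bound the number of possible exceptions, but we do not exclude them in general.
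\end{abstract}

\maketitle

\section{Introduction}
The Grothendieck ring $\K$ has a generator $[X]$ for each isomorphism class of complex varieties and a relation
\[
[X]=[Z]+[X\setminus Z]
\]
for each closed subvariety $Z\subseteq X$. Its multiplication comes from the product of varieties. Put $\LL:=[\mathbb A^1]$. Following Kuznetsov and Shinder \cite{KS}, we call two varieties $X$ and $Y$ \textbf{L-equivalent} if $\LL^r([X]-[Y])=0$ for some $r\geq0$. Two smooth projective varieties are \textbf{derived equivalent} if there is a $\C$-linear exact equivalence between their bounded derived categories of coherent sheaves.

Borisov \cite{Bor} showed that $\LL$ is a zero divisor. Hassett and Lai \cite{HL} and Ito, Miura, Okawa and Ueda \cite{IMOU} then found K3 surfaces that are L-equivalent but not isomorphic. These surfaces are derived equivalent, and Meinsma proposed that this always happens.

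\begin{conj}[{\cite[Conjecture~1.5]{Mei2}}]\label{LD}
L-equivalent projective hyperk\"ahler manifolds are derived equivalent.
\end{conj}

We are concerned with the case of dimension two. The \textbf{transcendental lattice} $T(S)$ of a K3 surface $S$ is the orthogonal complement of the N\'eron--Severi group in $H^2(S,\Z)$. A \textbf{Hodge isometry} is an isomorphism of Hodge structures that preserves the given bilinear forms. The following theorem of Mukai and Orlov turns this case into a problem of Hodge theory.

\begin{theorem}[{\cite[Theorem~3.3]{Orl}}]\label{Torelli}
Two projective K3 surfaces $S$ and $S'$ are derived equivalent if and only if $T(S)$ and $T(S')$ are Hodge isometric.
\end{theorem}

Efimov \cite{Efi} showed that the integral Hodge structures of L-equivalent smooth projective varieties become isomorphic after adding a common direct summand; see also Ekedahl \cite{Eke}. This invariant forgets the intersection form. If the only Hodge endomorphisms of $T(S)$ are the integers, then the Hodge structure determines the form up to a scalar, and in this way Meinsma \cite{Mei1} proved Conjecture \ref{LD} for very general K3 surfaces. Billi and Li Bassi \cite{BLB} applied the same method to cubic fourfolds and hyperk\"ahler manifolds.

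In the presence of real or complex multiplication, one Hodge structure can carry many inequivalent forms. So one first has to answer the following question. For K3 surfaces it is the rational version of Conjecture \ref{LD}.

\begin{que}\label{form}
Let $X$ and $Y$ be L-equivalent smooth projective varieties of dimension $n$. Are $H^n(X,\Q)$ and $H^n(Y,\Q)$, with their intersection forms, Hodge isometric?
\end{que}

In Theorem \ref{main} we answer this question positively in every dimension. The proof constructs an additive invariant of $\K$ that retains the Hodge structure together with the form and sends $\LL$ to $-1$. It refines the signature. It is also an analogue of the quadratic Euler characteristic of \cite{ABOWZ}, whose values are quadratic forms over the ground field. The construction rests on Bittner's presentation.

\begin{theorem}[{\cite[Theorem~3.1, Remark~3.2]{Bit}}]\label{Bittner}
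The additive group of $\K$ is generated by the classes of smooth projective varieties, subject only to the relations $[\emptyset]=0$ and $[\widetilde X]-[F]=[X]-[Z]$. Here $\widetilde X$ is the blow-up of $X$ along a smooth closed subvariety $Z$ and $F$ is the exceptional divisor.
\end{theorem}

In Theorem \ref{integral} we pass from rational to integral isometries by means of a determinant. Becerra and Lupercio \cite[\S4]{BL}, following Ganz, use the ideal class of such a determinant to detect torsion in $\K$. We need the hermitian form on it as well.

The consequences for K3 surfaces are collected in Theorem \ref{K3}. The rational version of Conjecture \ref{LD} holds for all of them. The conjecture itself holds whenever $\End(T(S))$ is the maximal order of its field of fractions, whatever that field is, and also for a class of non-maximal orders. For a general order we prove only that its failure is bounded by an explicit finite group. Thus we do not settle Conjecture \ref{LD} in full; the last section gives a pair of surfaces for which it stays open.

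\textbf{Conventions:} All varieties are complex and all K3 surfaces are projective. A smooth projective variety of a stated dimension is assumed to be connected. We write $H^k(X)$ for the quotient of $H^k(X,\Z)$ by its torsion subgroup. For a $\Z$-module $A$ we put $A_\Q:=A\otimes\Q$ and $A_p:=A\otimes\Z_p$.

\section{The Grothendieck group of Hodge forms}
A \textbf{Hodge lattice} is a free $\Z$-module of finite rank with a polarizable pure Hodge structure. We do not distinguish a Hodge structure from its Tate twists; formally, we always twist it to have weight $w\in\{0,1\}$. The symbols $\Hom$ and $\End$ refer to morphisms of Hodge structures, and direct summands are taken in this sense. The dual of $A$ is denoted by $A^\vee$. Recall that polarizable rational Hodge structures form a semisimple category in which, up to a twist, every object is isomorphic to its dual.

A \textbf{Hodge form} of weight $w$ is a Hodge lattice $M$ of weight $w$ with a $(-1)^w$-symmetric bilinear form $b$ such that $x\mapsto b(x,-)$ is an isomorphism of Hodge lattices $M\to M^\vee$. The adjoint of a morphism $\varphi$ with respect to given forms is denoted by $\varphi^\dagger$.

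Hodge isometry classes of Hodge forms of weight $w$ make up a commutative monoid under the orthogonal sum $\perp$. Let $G^w$ be its Grothendieck group and put $G:=G^0\oplus G^1$. We write $\langle M,b\rangle$, or just $\langle M\rangle$, for the class of a form. Thus $\langle M\rangle=\langle M'\rangle$ if and only if $M\perp N\cong M'\perp N$ for some Hodge form $N$.

The \textbf{hyperbolic form} on a Hodge lattice $A$ of weight $w$ is $A\oplus A^\vee$ with the pairing
\[
((a,x),(a',x'))\longmapsto x(a')+(-1)^wx'(a).
\]
Its class is denoted by $\hyp(A)$. Clearly $\hyp(A\oplus A')=\hyp(A)+\hyp(A')$.

The following is the usual reduction lemma for bilinear forms (compare \cite[Chapter~I]{Kne}). We include the proof since all splittings have to respect the Hodge structures.

\begin{lemma}\label{reduction}
Let $A$ be a totally isotropic direct summand of a Hodge form $(M,b)$. Then $A^\perp/A$ is a Hodge form and $\langle M\rangle=\langle A^\perp/A\rangle+\hyp(A)$.
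\end{lemma}

\begin{proof}
Choose a retraction $r:M\to A$ of Hodge lattices and define a morphism $s:A^\vee\to M$ by $b(s(x),m)=x(r(m))$. Put $\beta(x,x'):=b(s(x),s(x'))$. The map $(a,x)\mapsto a+s(x)$ pulls $b$ back to the pairing
\[
((a,x),(a',x'))\longmapsto x(a')+(-1)^wx'(a)+\beta(x,x')
\]
on $A\oplus A^\vee$. This pairing is perfect, so it defines a Hodge form $M(\beta)$ and we get a decomposition $M\cong M(\beta)\perp M_0$. Since $A^\perp=A\oplus M_0$, we have $M_0\cong A^\perp/A$.

It remains to see that $\langle M(\beta)\rangle=\hyp(A)$. The elements $((a,x),(0,x))$ of $M(\beta)\perp M(-\beta)$ make up a copy of the hyperbolic form on $A$. Its orthogonal complement consists of the elements $((a,0),(a',x'))$ such that $y(a+a')=\beta(y,x')$ for all $y\in A^\vee$. The second projection is a Hodge isometry from this complement onto $M(-\beta)$. Hence $\langle M(\beta)\rangle+\langle M(-\beta)\rangle=\hyp(A)+\langle M(-\beta)\rangle$.
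\end{proof}

Apply the lemma to $A^\vee$ inside the hyperbolic form on $A$, and to the diagonal inside $(M,b)\perp(M,-b)$. This gives
\begin{equation}\label{rules}
\hyp(A^\vee)=\hyp(A),\qquad \langle M,b\rangle+\langle M,-b\rangle=\hyp(M).
\end{equation}

Equality in $G$ does not by itself give an isometry, but it does so after a change of coefficients. We use the following version of Witt's cancellation theorem.

\begin{theorem}[{\cite{QSS}; see also \cite{Fir}}]\label{Witt}
Let $B$ be an algebra with involution that is finitely generated as a module over $\Q$, or over $\Z_p$ for an odd prime $p$. Let $P,P',P''$ be unimodular hermitian forms on finitely generated projective $B$-modules. If $P\perp P''\cong P'\perp P''$, then $P\cong P'$.
\end{theorem}

\begin{pro}\label{local}
Let $M$ and $M'$ be Hodge forms with $\langle M\rangle=\langle M'\rangle$ and let $R$ be $\Q$ or $\Z_p$. Then there is an element $\varphi\in\Hom(M,M')\otimes R$ with an inverse in $\Hom(M',M)\otimes R$. If $R\neq\Z_2$, then $\varphi$ can be chosen to be an isometry.
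\end{pro}

\begin{proof}
Choose $N$ with $M\perp N\cong M'\perp N$. Put $B:=\End(M\perp M'\perp N)\otimes R$, with the involution $\dagger$. The projections $e,e',e''$ onto the three summands are self-adjoint idempotents. Hence $eB$, $e'B$ and $e''B$ are projective right $B$-modules on which $(x,y)\mapsto x^\dagger y$ is a unimodular hermitian form.

The $B$-linear maps $eB\to e'B$ are the left multiplications by the elements $\varphi$ of $e'Be=\Hom(M,M')\otimes R$. Such a map preserves the hermitian forms exactly when $\varphi^\dagger\varphi=e$. In the same way, the given Hodge isometry induces an isometry $eB\perp e''B\cong e'B\perp e''B$. If $R\neq\Z_2$, then we cancel $e''B$ by Theorem \ref{Witt}. If $R=\Z_2$, then we cancel the underlying module by the Krull--Schmidt theorem.
\end{proof}

\section{A positive answer to Question \ref{form}}
The class of the intersection form alone does not satisfy Bittner's relations. We correct it by hyperbolic terms coming from lower degrees.

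Let $K=(K^k)_{k\in\Z}$ be a sequence of Hodge lattices, where $K^k$ has weight congruent to $k$ modulo $2$ and $K^k=0$ for $k<0$. Suppose $(K^N,b)$ is a Hodge form, and put $m:=\lfloor N/2\rfloor$. We define
\[
\gamma_N(K,b):=(-1)^m\Big(\langle K^N,(-1)^mb\rangle+\sum_{j\geq1}(-1)^j\hyp(K^{N-2j})\Big)\in G.
\]
This expression is additive for direct sums that are orthogonal in degree $N$.

If $X$ is smooth and projective of dimension $n$, then by Poincar\'e duality $b_X(a,a'):=\int_Xa\cup a'$ makes $H^n(X)$ a Hodge form. Put
\[
\gamma(X):=\gamma_n(H^*(X),b_X)\in G,\qquad \eta(X):=\sum_k\hyp(H^k(X))\,z^k\in G[z].
\]
For a disconnected variety we add up the values on the components.

One calculation deals with both projective bundles and blow-ups.

\begin{lemma}\label{triangular}
Let $Z$ be smooth and projective of dimension $d$, let $s\geq1$ and put
\[
N:=d+s-1,\qquad K^k:=\bigoplus_{i=0}^{s-1}H^{k-2i}(Z).
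\]
Write $a[i]$ for the class $a$ placed in the summand with index $i$. Suppose $(K^N,b)$ is a Hodge form such that
\[
b(a[i],a'[i'])=\begin{cases}0&\mbox{if }i+i'<s-1,\\ \int_Za\cup a'&\mbox{if }i+i'=s-1.\end{cases}
\]
Then $\gamma_N(K,b)=0$ if $s$ is even, and $\gamma_N(K,b)=\gamma(Z)$ if $s$ is odd.
\end{lemma}

\begin{proof}
Put $g_t:=\hyp(H^{N-2t}(Z))$. The degrees $N-2t$ and $N-2(s-1-t)$ add up to $2d$, so the corresponding cohomology groups are dual. By \eqref{rules},
\begin{equation}\label{symmetry}
g_t=g_{s-1-t}.
\end{equation}

Let $A\subseteq K^N$ be the sum of the summands with $2i<s-1$. It is a totally isotropic direct summand. The sum of the summands with $2i\leq s-1$ is a primitive sublattice contained in $A^\perp$. By the same duality it has the same rank as $A^\perp$, so it equals $A^\perp$. Thus $A^\perp/A$ is zero for even $s$ and is $(H^d(Z),b_Z)$ for odd $s$. Lemma \ref{reduction} gives
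\[
\gamma_N(K,b)=(-1)^m\big(\langle A^\perp/A,(-1)^mb\rangle+\Sigma\big),
\]
where
\[
\Sigma:=\sum_{0\leq t<(s-1)/2}g_t+\sum_{j\geq1}(-1)^j(g_j+g_{j+1}+\dots+g_{j+s-1}).
\]
The coefficient of $g_t$ in the second sum is the sum of $(-1)^j$ over $\max(1,t-s+1)\leq j\leq t$. For $0\leq t\leq s-1$ it is $-1$ if $t$ is odd and $0$ if $t$ is even. For $t\geq s$ it is $0$ if $s$ is even and $(-1)^t$ if $s$ is odd.

\textbf{Case I:} $s$ is even. Then
\[
\Sigma=\sum_{0\leq t<(s-1)/2}g_t-\sum_{\substack{0\leq t\leq s-1\\ t\text{ odd}}}g_t.
\]
Each sum contains exactly one index from every pair $\{t,s-1-t\}$. So $\Sigma=0$ by \eqref{symmetry}.

\textbf{Case II:} $s=2e+1$. We use \eqref{symmetry} to replace each index $t<e$ by $2e-t$, and note that $g_{e+j}=\hyp(H^{d-2j}(Z))$. Let $\bar e\in\{0,1\}$ be the parity of $e$. Then
\[
\Sigma=\sum_{t>e}(-1)^tg_t-\bar e\,g_e=(-1)^e\sum_{j\geq1}(-1)^j\hyp(H^{d-2j}(Z))-\bar e\,\hyp(H^d(Z)).
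\]
We have $m=m_0+e$ with $m_0:=\lfloor d/2\rfloor$. By \eqref{rules},
\[
\langle H^d(Z),(-1)^mb_Z\rangle-\bar e\,\hyp(H^d(Z))=(-1)^e\langle H^d(Z),(-1)^{m_0}b_Z\rangle.
\]
Substituting these two identities gives $\gamma_N(K,b)=\gamma(Z)$.
\end{proof}

\begin{pro}\label{measure}
The assignments $\gamma$ and $\eta$ extend to group homomorphisms $\K\to G$ and $\K\to G[z]$. For all $x\in\K$ they satisfy
\[
\gamma(\LL x)=-\gamma(x),\qquad\eta(\LL x)=z^2\eta(x).
\]
\end{pro}

\begin{proof}
We use the projective bundle and blow-up formulas for integral cohomology \cite[Theorem~7.31, Lemma~7.32]{Voi}. They are direct sum decompositions of Hodge structures, so they remain valid modulo torsion.

Let $\pi:P\to Z$ be the projectivization of a vector bundle of rank $s$ on a connected smooth projective variety, and put $\xi:=c_1(\OO_P(1))$. The classes $a[i]:=\xi^i\cup\pi^*a$ identify $H^*(P)$ with the sequence $K$ of Lemma \ref{triangular}. Since $\pi_*\xi^l=0$ for $l<s-1$ and $\pi_*\xi^{s-1}=1$, the form $b_P$ satisfies the hypothesis of that lemma. Hence
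\begin{equation}\label{bundle}
\gamma(P)=\begin{cases}0&\mbox{if $s$ is even},\\ \gamma(Z)&\mbox{if $s$ is odd},\end{cases}
\qquad\eta(P)=(1+z^2+\dots+z^{2s-2})\,\eta(Z).
\end{equation}

Now we check the relations of Theorem \ref{Bittner}. Blowing up one component of the centre at a time, we may assume that $X$ and $Z$ are connected. Let $n$ be the dimension of $X$ and $c$ the codimension of $Z$. There is nothing to check if $c\leq1$, so assume $c\geq2$.

Let $\rho:\widetilde X\to X$, $\iota:F\to\widetilde X$ and $\pi:F\to Z$ be the natural maps and put $\xi:=c_1(\OO_F(1))$. Take the sequence $K$ of Lemma \ref{triangular} with $s=c-1$, so that $N=n-2$. Then
\[
H^k(\widetilde X)=\rho^*H^k(X)\oplus K^{k-2},
\]
where $a[i]$ is identified with $\iota_*(\xi^i\cup\pi^*a)$. In degree $n$ the two summands are orthogonal, by the projection formula and because $\pi_*\xi^i=0$ for $i\leq c-2$. So both are Hodge forms, and the first is $(H^n(X),b_X)$. The normal bundle of $F$ is $\OO_F(-1)$, so on the second summand
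\[
b_{\widetilde X}(a[i],a'[i'])=-\int_F\xi^{i+i'+1}\cup\pi^*(a\cup a').
\]
Thus the form on $K^{n-2}$ is $-b$, where $b$ satisfies the hypothesis of Lemma \ref{triangular}. As $\lfloor n/2\rfloor=\lfloor N/2\rfloor+1$, we obtain
\[
\gamma(\widetilde X)-\gamma(X)=-\gamma_N(K,b)=\begin{cases}-\gamma(Z)&\mbox{if $c$ is even},\\0&\mbox{if $c$ is odd}.\end{cases}
\]
By \eqref{bundle} with $s=c$, this equals $\gamma(F)-\gamma(Z)$. Also
\[
\eta(\widetilde X)-\eta(X)=(z^2+\dots+z^{2c-2})\,\eta(Z)=\eta(F)-\eta(Z).
\]
So both maps extend to $\K$. The two identities follow from \eqref{bundle} with $P=Z\times\mathbb P^1$, since $\LL[Z]=[P]-[Z]$.
\end{proof}

\begin{theorem}\label{main}
Let $X$ and $Y$ be L-equivalent connected smooth projective varieties. Then they have the same dimension $n$ and
\[
\langle H^n(X),b_X\rangle=\langle H^n(Y),b_Y\rangle\quad\mbox{in }G.
\]
In particular, $H^n(X,\Q)$ and $H^n(Y,\Q)$ are Hodge isometric.
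\end{theorem}

\begin{proof}
Proposition \ref{measure} gives $\gamma(X)=\gamma(Y)$ and $\eta(X)=\eta(Y)$. The rank is a homomorphism $G\to\Z$, so $\eta(X)$ has degree $2\dim X$. Hence the dimensions agree. The equality of the coefficients of $\eta$ shows that the hyperbolic terms in $\gamma(X)$ and $\gamma(Y)$ agree as well. What remains is
\[
\langle H^n(X),(-1)^mb_X\rangle=\langle H^n(Y),(-1)^mb_Y\rangle,
\]
where $m=\lfloor n/2\rfloor$. Changing the sign of all forms is an automorphism of $G$, so we may drop the factor $(-1)^m$. The last assertion is Proposition \ref{local} with $R=\Q$.
\end{proof}

\section{Integral isometries from a hermitian determinant}
Let $(M,b)$ be a Hodge form. We say that a rational Hodge substructure $V\subseteq M_\Q$ is \textbf{isolated} if $\Hom(V,M_\Q/V)=0$ and $E:=\End(V)$ is commutative. In this case each simple factor of $V$ occurs only once in $M_\Q$. Being self-dual, it is orthogonal to all other simple substructures. So $b$ is non-degenerate on $V$, the algebra $E$ is a product of number fields, and the involution $a\mapsto\bar a:=a^\dagger$ preserves each of these fields. Let $\OO$ be the maximal order of $E$ and put
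\[
T:=V\cap M,\qquad\Lambda:=\End(T)\subseteq\OO,\qquad T^\flat:=\{x\in T:\OO x\subseteq T\}.
\]
Then $T^\flat$ is the largest $\OO$-stable sublattice of $T$. It contains $[\OO:\Lambda]\,T$, so it has finite index.

Suppose $M'$ is a Hodge form with $\langle M\rangle=\langle M'\rangle$. Then $M_\Q\cong M'_\Q$ by Proposition \ref{local}. Hence $M'_\Q$ has a unique substructure $V'$ isomorphic to $V$, and $V'$ is isolated. We define $T'$ and $T'^\flat$ from $V'$ in the same way.

\begin{pro}\label{determinant}
In this situation there is a Hodge isometry $f:V\to V'$ with $f(T^\flat)=T'^\flat$.
\end{pro}

\begin{proof}
Consider pairs $(I,h)$, where $I$ is an invertible $\OO$-module and $h$ is a non-degenerate $E$-valued hermitian form on $I_\Q$. Their isomorphism classes form an abelian group $\mathcal P$ under the tensor product. The identity is $\OO$ with the form $(a,a')\mapsto\bar aa'$.

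Let $N$ be a Hodge form of the same weight $w$ as $M$. The ring $\OO$ acts on $P(N):=\Hom(T^\flat,N)$ by precomposition. This module is finitely generated and torsion-free over $\Z$. It is therefore projective, as $\OO$ is a product of Dedekind domains. The formula
\[
h(f,g):=f^\dagger g\in E
\]
defines a hermitian form on $P(N)_\Q=\Hom(V,N_\Q)$. It is non-degenerate. Indeed, every morphism $N_\Q\to V$ is of the form $f^\dagger$, and by semisimplicity a non-zero $g$ has a non-zero composite with some such morphism.

Let $\det P(N)$ be the top exterior power of $P(N)$, taken separately over each factor of $\OO$. We give it the form
\[
(f_1\wedge\dots\wedge f_r,\,g_1\wedge\dots\wedge g_r)\longmapsto\det\big(h(f_i,g_j)\big)
\]
and denote its class in $\mathcal P$ by $\delta(N)$. Since $P(N\perp N')=P(N)\perp P(N')$, we obtain a group homomorphism $\delta:G^w\to\mathcal P$.

An element of $P(M)$ is an element $a\in E$ with $aT^\flat\subseteq T$. The lattice $aT^\flat$ is $\OO$-stable, so it lies in $T^\flat$. Hence $a$ is integral, that is, $a\in\OO$. Thus $P(M)=\OO$ and $\delta(M)$ is the identity.

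Consequently $\delta(M')$ is the identity as well. The module $P(M')$ has rank one over each factor of $\OO$, so it is its own determinant. It therefore has a generator $f$ with $f^\dagger f=1$. This $f$ is a Hodge isometry $V\to V'$ with $f(T^\flat)\subseteq T'$. Conjugation by $f$ identifies the maximal orders of $\End(V)$ and $\End(V')$, so in fact $f(T^\flat)\subseteq T'^\flat$.

Exchanging $M$ and $M'$ gives a Hodge isometry $g:V'\to V$ with $g(T'^\flat)\subseteq T^\flat$. The isometry $gf$ of $V$ has determinant $\pm1$ and maps $T^\flat$ into itself, so it maps $T^\flat$ onto itself. Hence $f(T^\flat)=T'^\flat$.
\end{proof}

It remains to compare the overlattices $T$ and $f^{-1}(T')$ of $T^\flat$. Put
\[
U:=\{a\in\OO:\bar aa=1\},\qquad U_2:=\OO_2^\times,\qquad U_p:=\{a\in\OO_p:\bar aa=1\}\mbox{ for odd }p.
\]
The \textbf{defect group} of $\Lambda$ is
\[
D(\Lambda):=\operatorname{coker}\Big(U\longrightarrow\prod_pU_p/(U_p\cap\Lambda_p^\times)\Big).
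\]
Each factor is finite, and only the primes dividing $[\OO:\Lambda]$ contribute. So $D(\Lambda)$ is finite, and it is trivial if $\Lambda=\OO$.

For $\varepsilon=(\varepsilon_p)\in\prod_pU_p$, let $\varepsilon T$ be the lattice in $V$ whose completions are the $\varepsilon_pT_p$. This makes sense because $\varepsilon_pT_p=T_p$ for almost all $p$. The elements of $U$ are Hodge isometries of $V$, so the Hodge isometry class of $\varepsilon T$ depends only on the image of $\varepsilon$ in $D(\Lambda)$.

\begin{theorem}\label{integral}
Let $X$ and $Y$ be L-equivalent smooth projective varieties of dimension $n$. Let $V\subseteq H^n(X,\Q)$ be isolated and let $V'\subseteq H^n(Y,\Q)$ be the substructure isomorphic to $V$. Put $T:=V\cap H^n(X)$ and $T':=V'\cap H^n(Y)$. Then $T'$ is Hodge isometric to $\varepsilon T$ for some $\varepsilon\in\prod_pU_p$. In particular, $T$ and $T'$ are Hodge isometric if the defect group of $\End(T)$ is trivial.
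\end{theorem}

\begin{proof}
By Theorem \ref{main}, the discussion above applies to $M=H^n(X)$ and $M'=H^n(Y)$. Take $f$ from Proposition \ref{determinant}. For a prime $p$, take $\varphi_p\in\Hom(M,M')\otimes\Z_p$ from Proposition \ref{local}.

Every morphism $M\to M'$ maps $T$ into $T'$, and every morphism $M'\to M$ maps $T'$ into $T$. Hence $\varphi_p(T_p)=T'_p$. Since $\Hom(V,V')=fE$, the restriction of $\varphi_p$ to $V\otimes\Q_p$ is $f\varepsilon_p$ for a unit $\varepsilon_p$ of $E\otimes\Q_p$. Thus
\[
f^{-1}(T'_p)=\varepsilon_pT_p.
\]

Let $a_1,\dots,a_r$ be a $\Z$-basis of $\OO$. Then $T^\flat$ is the kernel of the map $T\to(V/T)^r$ given by $x\mapsto(a_ix)_i$. By flatness, $T^\flat_p$ is the largest $\OO_p$-stable sublattice of $T_p$, and likewise for $T'$. Passing to the largest $\OO_p$-stable sublattices in the last equation therefore gives $T^\flat_p=\varepsilon_pT^\flat_p$. Hence $\varepsilon_p\in\OO_p^\times$.

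For odd $p$ both $\varphi_p$ and $f$ are isometries, so $\bar\varepsilon_p\varepsilon_p=1$. Thus $\varepsilon_p\in U_p$ for all $p$, and $f^{-1}(T')=\varepsilon T$.
\end{proof}

\begin{cor}
Let $X$ and $Y$ be L-equivalent, and suppose that both are smooth projective curves or both are smooth cubic threefolds. If the endomorphism ring of the Jacobian, respectively the intermediate Jacobian, of $X$ is the maximal order in a product of number fields, then $X\cong Y$.
\end{cor}

\begin{proof}
Apply Theorem \ref{integral} with $V$ the whole middle cohomology. The resulting Hodge isometry gives an isomorphism of principally polarized abelian varieties. Now use the Torelli theorem for curves, or for cubic threefolds \cite{CG}.
\end{proof}

\section{Conjecture \ref{LD} for K3 surfaces}
Let $S$ be a K3 surface. By Zarhin \cite{Zar}, the Hodge structure $T(S)_\Q$ is simple, its endomorphism algebra $E$ is a totally real field or a CM field, and the adjoint involution of $E$ is complex conjugation. The quotient $H^2(S,\Q)/T(S)_\Q$ is purely of type $(1,1)$. Hence $T(S)_\Q$ is isolated.

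We also recall two results of Huybrechts \cite[Theorems~0.1,~0.2]{Huy}. Suppose $H^2(S,\Q)$ and $H^2(S',\Q)$ are Hodge isometric. Then $S$ and $S'$ have isomorphic Chow motives with rational coefficients. Moreover they are joined by a \textbf{chain of twisted derived equivalences}: there are K3 surfaces $S=S_0,S_1,\dots,S_l=S'$, Brauer classes $\alpha_i,\beta_i$ on $S_i$, and equivalences $D^b(S_i,\alpha_i)\cong D^b(S_{i+1},\beta_{i+1})$.

\begin{theorem}\label{K3}
Let $S$ be a K3 surface, put $\Lambda:=\End(T(S))$, and let $\OO$ be the maximal order of the field $E=\Lambda_\Q$.
\begin{itemize}
\item[(a)] If a K3 surface $S'$ is L-equivalent to $S$, then $T(S)_\Q$ and $T(S')_\Q$ are Hodge isometric. The two surfaces are joined by a chain of twisted derived equivalences and have isomorphic rational Chow motives.
\item[(b)] The K3 surfaces L-equivalent to $S$ lie in at most $|D(\Lambda)|$ derived equivalence classes.
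\item[(c)] Every K3 surface L-equivalent to $S$ is derived equivalent to $S$ if one of the following holds:
\begin{itemize}
\item[(i)] $\Lambda=\OO$;
\item[(ii)] $E$ is totally real, $[\OO:\Lambda]$ is odd, and $\operatorname{Spec}\OO\to\operatorname{Spec}\Lambda$ is injective.
\end{itemize}
\end{itemize}
\end{theorem}

\begin{proof}
Theorem \ref{main} gives a Hodge isometry $H^2(S,\Q)\to H^2(S',\Q)$. It identifies the transcendental parts, and the results of Huybrechts give the rest of (a).

By Theorem \ref{integral}, the lattice $T(S')$ is Hodge isometric to some $\varepsilon T(S)$. These lattices lie in at most $|D(\Lambda)|$ Hodge isometry classes. So (b) follows from Theorem \ref{Torelli}.

For (c) it suffices to show that $D(\Lambda)$ is trivial. This is clear under (i). Assume (ii). The factor at $2$ is trivial because $\Lambda_2=\OO_2$. Let $p$ be odd. The involution of $E$ is the identity and $\OO_p$ is a product of domains, so $U_p$ consists of the elements $1-2e$ with $e$ an idempotent of $\OO_p$. The rings $\Lambda_p$ and $\OO_p$ are products of local rings indexed by the primes above $p$ in $\Lambda$ and in $\OO$. The map between these two sets of primes is surjective by integrality and injective by assumption. So the two rings have the same number of idempotents, and every idempotent of $\OO_p$ lies in $\Lambda_p$. Hence $U_p\subseteq\Lambda_p^\times$.
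\end{proof}

The next example shows that even part (a) cannot be deduced from the integral Hodge structures alone.

\begin{example}
Let $\OO=\Z[\sqrt3]$ and $u=2+\sqrt3$, a totally positive unit. On $T:=\OO^3$ define
\[
b(x,y):=\operatorname{Tr}\big(\sqrt3\,x_1y_1+\sqrt3\,x_2y_2-x_3y_3\big),\qquad b'(x,y):=b(ux,y).
\]
Both forms are even of signature $(2,4)$. Let $W\subseteq T\otimes\mathbb R$ be the eigenspace on which $\sqrt3\in\OO$ acts by its positive value. On $W$ the form $b$ has signature $(2,1)$ and $b'$ is a positive multiple of $b$.

Choose $\omega\in W\otimes\C$ with $b(\omega,\omega)=0$ and $b(\omega,\bar\omega)>0$ which is orthogonal to no non-zero element of $T$. This is possible, since each such element excludes at most two points of the conic $b(\omega,\omega)=0$. The period $\omega$ defines the same Hodge structure on $T$ for $b$ and for $b'$. Both lattices embed primitively in the K3 lattice \cite[Corollary~2.10]{Mor}. By the surjectivity of the period map, they are the transcendental lattices of K3 surfaces $S$ and $S'$ of Picard number $16$.

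Since $u$ is a unit, the dual lattice $T^*\subseteq T_\Q$ is the same for both forms. Each of $H^2(S)$ and $H^2(S')$ is the fibre product of $T^*\to T^*/T$ with a surjection $\Z^{16}\to T^*/T$, where $\Z^{16}$ has type $(1,1)$. The group $T^*/T$ is generated by fewer than $16$ elements, so any two such surjections differ by an automorphism of $\Z^{16}$. Hence $S$ and $S'$ have isomorphic integral Hodge structures in every degree.

Over $\Q$, the first two coordinates contribute hyperbolic planes to both $b$ and $b'$. The third contributes the diagonal form with entries $-2,-6$ to $b$, and the one with entries $-1,-3$ to $b'$. These binary forms are not isometric, because $x^2+3y^2=2$ has no rational solution. By Theorem \ref{K3}(a), the surfaces $S$ and $S'$ are not L-equivalent.
\end{example}

\section{Further Remarks}
The defect group need not be trivial. Give $\Z[i]$ the form $\operatorname{Tr}(x\bar y)$ and consider the sublattices
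\[
T:=\Z+7\Z[i],\qquad T':=\Z(1+i)+7\Z[i].
\]
With the orientation of $\C$, they are the transcendental lattices of two K3 surfaces of Picard number $20$, and $\Lambda=\Z[7i]$. Since $2$ is a square in $\Z_7$, we have $T'=\varepsilon T$ with $\varepsilon_7=(1+i)/\sqrt2\in U_7$ and $\varepsilon_p=1$ for $p\neq7$. So Theorem \ref{integral} does not separate the two surfaces. They are not derived equivalent, as $T$ contains a vector of square $2$ and $T'$ does not. Conjecture \ref{LD} predicts a negative answer to the following question.

\begin{que}
Are the K3 surfaces with transcendental lattices
$\left(\begin{smallmatrix}2&0\\0&98\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}4&2\\2&50\end{smallmatrix}\right)$ L-equivalent?
\end{que}

For a hyperk\"ahler manifold of higher dimension, Theorem \ref{main} controls the form in the middle degree, whereas the Torelli theorems involve the Beauville--Bogomolov form in degree two. We do not know the answer to the analogue of Theorem \ref{K3}(a).

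\begin{que}
Let $X$ and $Y$ be L-equivalent projective hyperk\"ahler manifolds of the same deformation type. Are the transcendental parts of $H^2(X,\Q)$ and $H^2(Y,\Q)$ Hodge isometric for the Beauville--Bogomolov forms?
\end{que}

\end{document}
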